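# A Single Threshold and Bounds on the Exponents for Interfaces Driven Through Random Media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Edwards–Wilkinson equation with quenched noise on a lattice substrate of any dimension. We prove that it has a single critical force: below it the interface is pinned, and above it the interface advances with positive velocity. We also prove that the width at the threshold grows at most as $L^{2-a}$ with $a>0$. It follows that the pinning length diverges at most as a power, and that the velocity is bounded below by a power of the distance to the threshold. The noise may have any intensity, and no scaling form is assumed.

---

Fluid fronts in porous media and domain walls in disordered magnets stop when they are pushed weakly and move when they are pushed strongly. Scaling theories of this transition take for granted that the two regimes meet at one critical force, and that lengths and times near this force are governed by powers. This Letter derives the first statement, and power-law bounds towards the second, from the equation of motion.

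The height $h(x,t)\in\mathbb R$ above the site $x\in\mathbb Z^d$ obeys

$$\partial_t h=\Delta h+F+\eta(x,h),\qquad h(x,0)=0,\tag{1}$$

where $\Delta$ is the lattice Laplacian and $F$ is the pushing force. We assume that the columns $\eta(x,\cdot)$ are independent copies of a continuous stationary process with

$$\Big\langle\max_{0\le y\le1}|\eta(0,y)|^{q+1}\Big\rangle<\infty,\qquad q=40(d+2).$$

Random-field, random-bond and random-phase periodic disorder are all allowed. By *Gaussian noise* we mean $\eta(x,y)=\int\Gamma(y-y')\,dW_x(y')$, with independent Brownian motions $W_x$ and a smooth kernel $\Gamma$ supported in $[-1,1]$, with $\int\Gamma\ne0$.

By the Borel–Cantelli lemma, $|\eta(x,y)|$ is at most a random constant times $(1+|x|+|y|)^{1/2}$. Limits of finite-volume solutions therefore give solutions of (1) that grow at most linearly in $|x|$ on bounded time intervals. Our statements hold for all solutions with this growth.

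López, Rodríguez, Hernández-Machado and Díaz-Guilera [1] treated the continuum version of (1) at weak noise. They postulated a pinning length that diverges as a power of $F-F_c$, and obtained exponents with two fitted parameters. The functional renormalization group [2,3], now carried to three loops [4], a mapping to sandpiles [5] and simulations [6] give accurate exponents, but not proofs.

The rigorous results are much weaker. For various obstacle models, pinning is known at small force [7] and positive velocity at large force [8,9]. Dondl and Scheutzow [9] asked whether (1) with independent obstacles can have an intermediate phase, unpinned but with zero velocity. They showed that this happens for strongly correlated obstacles. Bodineau and Teixeira [10] gave a finite-size criterion for ballistic motion, and verified it up to the threshold for a discrete Lipschitz line in the plane. A recent account is given in [11].

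Our aim is to exclude the intermediate phase in every dimension, with quantitative bounds. Let $\Lambda_L=\{x\in\mathbb Z^d:|x|<L\}$. Let $U_L^F$ be the lowest equilibrium of (1) in $\Lambda_L$ that vanishes outside $\Lambda_L$. For a random configuration $u$, let $\|u\|$ be the least number such that

$$P(\max|u|>y)\le(\|u\|/y)^q\quad\text{for all }y>0.$$

Then $\langle\max|u|\rangle\le2\|u\|$, and adding a deterministic $\psi$ increases $\|u\|$ by at most $\max|\psi|$. Positive constants $c,C,c_0,C_0,\dots$ depend only on $d$, while $A$ may also depend on the law of the noise.

**Theorem 1.** *There are a force $F_c$ and an exponent $a=a(d)>0$ such that the width $\sigma(L)=\|U_L^{F_c}\|$ satisfies*

$$\sigma(L)\le A\,L^{2-a}\qquad(L\ge1).$$

*For Gaussian noise and $d<4$, also $\sigma(L)\ge A^{-1}L^{(4-d)/3}$.*

**Theorem 2.** *Let $\epsilon=|F-F_c|>0$, and let the pinning length $L_c$ be the least positive integer with $\sigma(L_c)\le c_0\epsilon L_c^2$. Fix a site $x$.*

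*(i) If $F<F_c$, then $h(x,t)$ stays for all time below a random height of mean at most $C\epsilon L_c^2$.*

*(ii) If $F>F_c$, there is a random time $t_0$ with $\langle t_0\rangle\le CL_c^{d+2}$ such that*

$$h(x,t)\ge c\,\epsilon L_c^{-d}\,t\qquad\text{for all }t\ge t_0.$$

In particular, for $0<F-F_c\le1$ we have $L_c\le A\epsilon^{-1/a}$ and, almost surely,

$$\liminf_{t\to\infty}\frac{h(x,t)}t\ge A^{-1}(F-F_c)^{1+d/a}.\tag{2}$$

The proof uses the ordering of interfaces [12] and the statistical tilt symmetry [3], which has been applied rigorously to ground states in [13]. The recursion over scales is related to that of [10]. Contact with paraboloids and contraction between scales are ideas from stochastic homogenization [14]. The main new step is to bound the effect of resampling a block of the medium by that of a small extra force. The tilt symmetry gives the response to this force exactly, and an influence inequality [15] then makes the rescaled width decrease.

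*Stable configurations and tilt symmetry.—* For a finite set $B$, let $\partial B$ be its outer boundary and $\bar B=B\cup\partial B$. Let $H_Bb$ be the harmonic extension of boundary values $b$. Let $\tau_B$ solve $-\Delta\tau_B=1$ with zero boundary values. For $r\ge1$, the maximum principle gives

$$(r^2-|x|^2)/2d\le\tau_{\Lambda_r}(x)\le2r^2/d.$$

Given a force field $f$, a configuration $w$ is *$f$-stable* at $x$ if

$$\Delta w(x)+f(x)+\eta(x,w(x))\le0.$$

Stability at $x$ is preserved when the neighbors of $x$ are lowered. Hence a finite-valued infimum of stable configurations is stable.

Since $\eta$ is sublinear in the height, $H_Bb+p\tau_B$ is stable in $B$ for large $p$. For the same reason, no stable configuration can touch $H_Bb-p\tau_B$ from above in $B$ when $p$ is large. There is therefore a lowest configuration $U_B^f[b]$ that is stable in $B$ and at least $b$ on $\partial B$. It equals $b$ on $\partial B$ and, by continuity, it is an equilibrium. Thus $U_L^F=U_{\Lambda_L}^F[0]$.

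We need two variants. The first is $V_B^F$, the lowest nonnegative configuration that is $F$-stable in $B$. The second is the *tethered* interface $u_N^f$, as in [16]. It is the lowest configuration on the torus $(\mathbb Z/4N\mathbb Z)^d$ with

$$\Delta u-N^{-2}u+f+\eta(x,u)\le0.$$

The local form of being lowest is the following. We call $u$ *$f$-free above $\phi$* in $\Lambda$ if, for every finite $B\subset\Lambda$ and every $w$ that is $f$-stable in $B$,

$$w\ge\phi\text{ in }B\ \text{ and }\ w\ge u\text{ on }\partial B\quad\Longrightarrow\quad w\ge u\text{ in }B.$$

This property survives when $f$ or $\phi$ is raised. It holds in three cases:

- $U_B^f[b]$ is $f$-free in $B$ above any $\phi$.
- $U_B^F[0]$ and $V_B^F$, extended by zero, are $F$-free above $0$ in all of $\mathbb Z^d$.
- $u_N^F$ is $(F-N^{-2}\phi)$-free above $\phi$.

In each case, replacing $u$ by $\min(u,w)$ on the test set would otherwise give a lower admissible configuration.

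For deterministic $\psi$, the tilted medium $\eta^\psi(x,y)=\eta(x,y+\psi(x))$ has the same law as $\eta$. A configuration $w$ at force $f$ in $\eta$ corresponds to $w-\psi$ at force $f+\Delta\psi$ in $\eta^\psi$. Writing $G=(N^{-2}-\Delta)^{-1}$ on the torus, we obtain the equalities in law

$$U_B^{F+p}[b]\overset{\rm law}=U_B^F[0]+H_Bb+p\tau_B,\qquad u_N^{F+f}\overset{\rm law}=u_N^F+Gf.\tag{3}$$

*Propagation to larger scales.—* For an integer $L\ge1$ and $\delta>0$, call $(L,F,\delta)$ *good* if $\|U_L^F\|\le\delta L^2$ or $\|u_L^F\|\le\delta L^2$. We show that one good triple controls all larger scales.

Fix a good triple and a large constant $m_0=m_0(d)$. Set $\kappa_0=16d+8$, $v_0=2^{-d-4}L^{-d}$, and

$$m_{k+1}=m_k^{3/2},\qquad\kappa_{k+1}=\kappa_k+\frac{2d}{m_k},\qquad v_{k+1}=\Big(1-\frac1{m_k}\Big)v_k,$$

$$\ell_k=m_k^6L,\qquad T_k=\ell_k^2/v_k.$$

For large $m_0$ we have $\kappa_k\le\kappa:=2\kappa_0$ and $v_k\ge v_0/2$.

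Two events describe atypical behavior. The first says that an interface lags in spite of an excess force. For $s>0$, let $E_k^-(s)$ be the event that there is a function $h$ on $\bar\Lambda_{\ell_k}\times[-T_k,0]$, Lipschitz in time, such that:

(a) wherever $x\in\Lambda_{\ell_k}$ and $h<s\ell_k^2$, the time derivative exists and $\partial_th\ge\Delta h+F+\kappa_ks+\eta(x,h)$;

(b) $h(x,t)\ge v_kst$ everywhere;

(c) $h(x,0)\le sL^2$ for some $|x|\le L/2$.

The second says that an interface is not stopped in spite of a reduced force. Let $E_k^+(s)$ be the event that there is $u\le0$ on $\bar\Lambda_{\ell_k}$ which is $(F-\kappa_ks)$-free above $-s\ell_k^2$ in $\Lambda_{\ell_k}$, and which has $u(x)\ge-sL^2$ for some $|x|\le L/2$.

These events are projections of Borel sets, so they are measurable after completion. We write $E_k^\pm(s;z,\psi)$ for the same events in the medium $\eta^\psi$, centered at $z$. They have the same probabilities, and they depend only on the columns in $z+\Lambda_{\ell_k}$. Centers will be taken from a fixed maximal set $Z\subset\mathbb Z^d$ with mutual distances greater than $L/2$.

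**Lemma 1.** *For all $k\ge0$ and $s\ge C_0\delta$,*

$$P(E_k^\pm(s))\le\big(C_0\delta/(m_ks)\big)^q.$$

*Proof.* Consider first $k=0$. For deterministic $\phi$, take the configuration that makes the triple good, computed in $\eta^\phi$, and add $\phi$ to it. With probability at least $1-(\delta/s)^q$, the result $w$ satisfies $|w-\phi|\le sL^2$. In $\Lambda_L$ it is then $(F-s-\Delta\phi)$-stable, and $(F+7s-\Delta\phi)$-free above $\phi-7sL^2$. We show that such a $w$ excludes $E_0^\pm(s)$, which gives the claim with $C_0=m_0$.

For $E_0^+$, take $\phi=8s|x|^2-7sL^2$. Then $w\ge0$ on $\partial\Lambda_L$ and $w\ge-8sL^2$ inside, so freeness of $u$ gives $u\le w$. But $w\le-4sL^2$ for $|x|\le L/2$, a contradiction.

For $E_0^-$, take $\phi=6sL^2-8s|x|^2$. Then $w\le-sL^2$ on $\partial\Lambda_L$, $w\ge3sL^2$ for $|x|\le L/2$, and $w\le7sL^2$ throughout. Moreover $w$ is $(F+\kappa_0s-s)$-free above $-sL^2$. Put $T=L^2/v_0$ and, for $-T\le t\le0$,

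$$g(x,t)=\min_{t\le t'\le0}h(x,t')\ge-sL^2.$$

This function is Lipschitz and nondecreasing in $t$. By (c), the set $B_t=\{x\in\Lambda_L:g(x,t)<w(x)\}$ is never empty. For almost every $t$ and all $x\in B_t$,

$$\partial_tg\ge\Delta g+F+\kappa_0s+\eta(x,g).$$

Indeed, at a minimizing time $t'$ we have $\partial_th(x,t')\le\partial_tg(x,t)$ and $\Delta h(x,t')\ge\Delta g(x,t)$.

If $\partial_tg\le s$ throughout $B_t$, then $g$ is $(F+\kappa_0s-s)$-stable in $B_t$, contradicting the freeness of $w$. Hence $\sum_{\Lambda_L}(w-g)_+$ decreases at rate at least $s$ for a time $T$. Its initial value is at most $8sL^2(2L)^d=sT/2$, so this is impossible.

We now pass from $k$ to $k+1$. Write $m=m_k$, so that $\ell_{k+1}=m^9L$. Let $h$ realize $E_{k+1}^-(s)$. Let $\chi$ be any function with $\Delta\chi\ge0$ and $0\le\chi\le Cm^{16}sL^2$ on $\bar\Lambda_{\ell_{k+1}}$. Minimize

$$\Phi=h-v_kst+s|x|^2/m-\chi.$$

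By (c), $\min\Phi\le2sL^2$. By (b), $\Phi\ge s(v_k|t|+|x|^2)/m-\chi$. A minimizer $(x_*,t_*)$ therefore satisfies

$$v_k|t_*|+|x_*|^2\le Cm^{17}L^2\le\ell_{k+1}^2/16.$$

Choose $z\in Z$ within $L/2$ of $x_*$. Round $\min\Phi+v_kst_*$ down to $\lambda\in sL^2\mathbb Z$, and put $\psi=\lambda+\chi-s|x|^2/m$. The function

$$\tilde h(x,t)=h(z+x,t_*+t)-\psi(z+x)$$

is defined on $\bar\Lambda_{\ell_k}\times[-T_k,0]$ and satisfies (b) and (c) at level $k$. Since $\psi+ms\ell_k^2\le s\ell_{k+1}^2$, it obeys the inequality in (a) in the tilted medium wherever $\tilde h<ms\ell_k^2$, with force $F+\kappa_ks+\Delta\chi$.

Thus $E_k^-(s;z,\psi)$ occurs. If $\Delta\chi\ge\kappa ms$ on $z+\Lambda_{\ell_k}$, then $E_k^-(ms;z,\psi)$ occurs as well. There are at most $Cm^{9(d+2)}$ possible pairs $(z,\lambda)$.

Apply this first with $\chi=0$, obtaining $(z,\lambda)$. Apply it again with $\chi=\kappa ms\,\omega(x_1-z_1)$, where $\omega(r)=r^2$ for $|r|\le4\ell_k$ and $\omega$ is continued by its tangents. This gives a second pair $(z',\lambda')$.

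If the balls of radius $\ell_k$ around $z$ and $z'$ are disjoint, the two events associated with these fixed pairs are independent. Otherwise the second ball lies in $z+\Lambda_{3\ell_k}$, where $\Delta\chi\ge\kappa ms$. A union bound over the pairs gives

$$P(E_{k+1}^-(s))\le Cm^{18(d+2)}\big[P(E_k^-(s))^2+P(E_k^-(ms))\big].\tag{4}$$

For $E^+$, minimize the same $\Phi$ with the time-independent function $h=-u$. In the medium $\eta^{-\psi}$, the configuration $u+\psi\le0$ is $(F-\kappa_ks-\Delta\chi)$-free above $-ms\ell_k^2$. So (4) also holds for $E^+$.

By induction, the bracket in (4) is at most $2m^{-2q}(C_0\delta/s)^q$. For large $m_0$ we have $2Cm^{18(d+2)}\le m^{q/2}$, which gives the claim at level $k+1$. ∎

**Lemma 2.** *There is $C_1\ge1$ such that, for $p\ge C_1\delta$,*

$$P(\max|u|>pN^2)\le\frac LN\Big(\frac{C_1\delta}p\Big)^q.\tag{5}$$

*Here either $u=U_N^F$ with real $N\ge L$, or $u=u_N^F$ with integer $N\ge\ell_0$. In particular, $\|u\|\le C_1\delta N^2$.*

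*Proof.* Let $\ell_k\le N<\ell_{k+1}$ and $s=p/(16\kappa)$. Suppose that $-2pN^2\le\min u<-pN^2$.

First let $u=U_B^F[0]$ for any $B\subset\Lambda_N$. The minimum of $u-p|x|^2/32$ over $\Lambda_{4N}$ is attained in $B$. Take $z\in Z$ within $L/2$ of a minimizer, round the minimum down to $\lambda\in sL^2\mathbb Z$, and set $\psi=\lambda+p|x|^2/32$. Then $\Delta\psi\ge\kappa s$ and $\psi\le-pN^2/2$ in $\Lambda_{4N}$. Wherever $u-\psi<s\ell_k^2$, we have $u<0$, so $u$ is stable there. Hence $u-\psi$ realizes $E_k^-(s;z,\psi)$.

For $u=u_N^F$, minimize $u$ itself and take $\psi=\lambda$. Wherever $u-\psi<s\ell_k^2$, the tether supplies an extra force of at least $p/2\ge\kappa s$, so the same event occurs.

If instead $pN^2<\max u\le2pN^2$, reverse the signs. The freeness properties listed above then give an event $E_k^+$.

In each case there are at most $C(N/L)^{d+2}$ pairs $(z,\lambda)$. Since $m_k^9>N/L$, Lemma 1 bounds the total probability by $C(N/L)^{d+2-q/9}(\delta/p)^q$. Summing over $p,2p,4p,\dots$ gives (5). For $L\le N<\ell_0$, use $B=\Lambda_N\subset\Lambda_{\ell_0}$ and enlarge $C_1$. ∎

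*Contraction of the width.—* Lemma 2 loses a constant factor. We now show that, after a small change of the force, one can gain a factor instead.

**Lemma 3.** *There is an integer $M=M(d)\ge4$ with the following property. Let $(L,F,\delta)$ be good, put $\gamma=C_1\delta$, and suppose that*

$$\|U_r^F\|\le10\gamma r^{3/2}L^{1/2}\qquad(1\le r\le L).\tag{6}$$

*Then $(ML,F',\delta/2)$ is good for some $F'$ with $|F'-F|\le\gamma$.*

*Proof.* Let $M\ge m_0^6$, $N=ML$ and $u=u_N^F$. By (5), the event $\Omega=\{\max|u|\le\gamma N^2\}$ has probability at least $1-1/M$. By (5) and (6), $\|U_r^F\|\le10\gamma r^{3/2}N^{1/2}$ for all $1\le r\le N$.

**Step 1: comparison with harmonic functions.** Take a ball $B=z+\Lambda_r$ with $1\le r\le N$, deterministic boundary values $b$, and a tolerance $e$ with $\gamma r^2\le e\le\gamma N^2$. Call $(B,b,e)$ *regular* if, for both signs, $w_\pm=U_B^{F\pm2\gamma}[b\pm e]$ is within $e$ of $H_Bb\pm(e+2\gamma\tau_B)$. By (3), this fails with probability at most $2P(\max|U_r^F|>e)$.

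Suppose that $\Omega$ holds, the triple is regular, and $|u-b|\le e$ on $\partial B$. Then $u$ is $(F-2\gamma)$-stable, so $u\ge w_-$. Also $w_+\ge-2\gamma N^2$, so freeness gives $u\le w_+$. Therefore

$$|u-H_Bb|\le6e\quad\text{in }B.\tag{7}$$

**Step 2: a modulus of continuity.** Let $S=\max_{x\ne y}|u(x)-u(y)|/|x-y|^{1/2}$, with distances on the torus. We claim that, for $D\ge C$,

$$P\big(\Omega,\ S>D\gamma N^{3/2}\big)\le CD^{-q}.\tag{8}$$

Let $J\ge8$ be a constant to be fixed, and let $D\ge J$. Suppose that $\Omega$ holds and $S_0<S\le2S_0$, where $S_0=2^iD\gamma N^{3/2}$ and $i\ge0$. Let $x,y$ attain $S$, and put $\rho=|x-y|$. Let $r$ be the power of two in $[J\rho,2J\rho)$, and put $e=S_0r^{1/2}/J$. Since $S_0\rho^{1/2}\le2\gamma N^2$, we have $r\le N$ and $\gamma r^2\le e\le\gamma N^2$.

Choose $z$ within $r/4$ of $x$ from a fixed set of $C(N/r)^d$ centers, and let $B=z+\Lambda_r$. Rounding the values of $u$ on a net of spacing $cr/J^2$ shows that, on $\partial B$, $u$ is within $e$ of one of $C(J)(N/r)^{1/2}$ deterministic functions $b$. This $b$ has oscillation at most $CJe$.

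The interior gradient estimate for lattice harmonic functions [17] gives

$$|H_Bb(x)-H_Bb(y)|\le C(\rho/r)\operatorname{osc}b\le Ce.$$

If the triple were regular, (7) would yield

$$S_0\rho^{1/2}<|u(x)-u(y)|\le Ce\le CJ^{-1/2}S_0\rho^{1/2},$$

with $C$ independent of $J$. Fix $J$ so large that this is false. Then one of the listed triples is irregular. Each is irregular with probability at most $C\big(r/(2^iDN)\big)^q$. Summing over the $C(N/r)^{d+1/2}$ triples, over $r$ and over $i$ proves (8).

**Step 3: resampling a block.** Let $n\ge8d$ be an integer and let $M$ be a multiple of $n$. Divide the torus into $n^d$ equal cubes. For each cube $Q$, choose $z\in Q$ and let $B=z+\Lambda_r$ with $r=8dN/n$. All of $Q$ is within $r/2$ of $z$.

Let $\eta'$ be the medium $\eta$ with the columns in $Q$ independently resampled. Let $u_Q^\pm$ be the tethered interfaces at forces $F\pm C_2\gamma1_B$, where $C_2=22d+46$. We claim that

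$$P\big(u_Q^-[\eta]\le u[\eta']\le u_Q^+[\eta]\big)=1-o(1)\tag{9}$$

as $M\to\infty$, at a rate depending only on $n$ and $d$.

Put $e=\gamma r^2$. By (8), outside an event of probability $1/M+CD^{-q}$, the event $\Omega$ holds and $u[\eta]$ is within $e$ on $\partial B$ of one of $C(n,D)$ deterministic functions $b$. By (3) and (5), outside a further event of probability $C(n,D)/M$, two things hold for all these $b$:

- The triple $(B,b,e)$ is regular in $\eta$.
- The configuration $w=U_B^{F-22d\gamma}[b+e]$, computed in $\eta'$, is within $e$ of $H_Bb+e-22d\gamma\tau_B$.

Take the $b$ that approximates $u[\eta]$. On $\partial B$ we have $w\ge u[\eta]$. On $Q$ we have $\tau_B\ge3r^2/(8d)$, so (7) gives $w\le H_Bb-6e\le u[\eta]$. Throughout $B$ we have $w\ge-46\gamma N^2$. Hence $w$ satisfies the tethered inequality in $B$, in the medium $\eta'$ and at force $F-C_2\gamma$.

Now replace $u[\eta]$ by $\min(u[\eta],w)$ in $B$. The result equals $w$ on $Q$, the only place where the two media differ. It therefore satisfies the tethered inequality everywhere, in $\eta'$ and at force $F-C_2\gamma1_B$. This proves $u_Q^-[\eta']\le u[\eta]$. The probability of failure is $o(1)$, as one sees by letting $M\to\infty$ and then $D\to\infty$.

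Exchanging $\eta$ and $\eta'$ gives the first inequality in (9). Tilting both media by $C_2\gamma G1_B$ preserves their joint law and gives the second.

**Step 4: concentration at one site.** Let $X=u(0)/(\gamma N^2)$, and define $X_Q^\pm$ from $u_Q^\pm$ in the same way. Then $X_Q^-\le X\le X_Q^+$. By (3), $X_Q^\pm$ has the law of $X\pm g_Q$, where $g_Q=C_2N^{-2}(G1_B)(0)$. For every level $y$ it follows that

$$p_Q(y):=P(X_Q^-\le y<X_Q^+)\le P(|X-y|\le g_Q).\tag{10}$$

The shifts satisfy

$$\sum_Qg_Q\le C,\qquad\max_Qg_Q\le C/n.\tag{11}$$

The first bound holds because $G1=N^2$ and the balls have bounded overlap. For the second, enlarge $B$ to a slab of width $2r$ and use that the one-dimensional kernel of $G$ is at most $CN$.

We use the following form of the theorem of Bourgain, Kahn, Kalai, Katznelson and Linial [15]. Let $\varphi$ be a $\{0,1\}$-valued function of finitely many independent variables, each taking finitely many values. Let the influence $I_i$ be the probability that some change of the $i$th variable alone changes $\varphi$. Then, with a universal $c>0$,

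$$\sum_iI_i\ge c\operatorname{Var}(\varphi)\log\frac1{2\max_iI_i}.\tag{12}$$

Since (9) controls only typical changes of a block, we discretize before applying (12) to $\varphi=1\{X\le y\}$. Draw $K$ independent copies of the noise in each cube. Let $\hat P$ be the product measure that picks one copy uniformly in each cube.

For any event $E$, $\hat P(E)$ has mean $P(E)$ and variance at most $n^d/K$, because two independent picks share a copy with at most this probability. By (9), the influence $I_Q$ under $\hat P$ is at most $\hat P(X_Q^-\le y<X_Q^+)$ plus a nonnegative term of mean at most $K\cdot o(1)$.

Choose $K$ and then $M$ large, depending only on $n$ and $d$. For each $y$ there is then a draw for which $I_Q\le p_Q(y)+n^{-d}$ for all $Q$, and for which the variances of $\varphi$ under $\hat P$ and $P$ differ by at most $n^{-d}$.

By (10), (11) and Markov's inequality, $\max_Qp_Q(y)\le n^{-1/2}$ except on a set of levels of length $Cn^{-1/2}$. For the other levels, and for large $n$, (12) gives

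$$P(X\le y)P(X>y)\le n^{-d}+\frac C{\log n}\Big(1+\sum_Qp_Q(y)\Big).$$

Also $\int\sum_Qp_Q(y)\,dy\le2\sum_Qg_Q\le C$. Let $\bar X$ be $X$ truncated to $[-1,1]$, and let $\mu=\langle\bar X\rangle$. Comparing $\bar X$ with an independent copy, we obtain

$$\langle|\bar X-\mu|\rangle\le2\int_{-1}^1P(X\le y)P(X>y)\,dy\le\frac C{\log n}.\tag{13}$$

**Step 5: concentration at all sites.** By translation invariance, (13) holds at every site with the same $\mu$. Let $Y=\max|N^{-2}u-\mu\gamma|$. When $S\le D\gamma N^{3/2}$, this maximum is determined to within $\delta/4$ by $C(D)$ fixed sites. Hence

$$P(Y>\delta/2)\le\frac1M+CD^{-q}+\frac{C(D)}{\log n}.$$

Choose $D$, then $n$, then $M$, so that the right side is at most $(4C_1)^{-q}$. This gives $P(Y>p)\le(\delta/2p)^q$ for $p\le2\gamma$. For $p>2\gamma$, (5) gives

$$P(Y>p)\le M^{-1}(2\gamma/p)^q\le(\delta/2p)^q.$$

Set $F'=F-\mu\gamma$. By (3), $Y$ has the law of $N^{-2}\max|u_N^{F'}|$, so $(N,F',\delta/2)$ is good. ∎

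*The roughness at the threshold.—* We now prove Theorem 1. The ball $\Lambda_1$ is a single site, and the height $y$ of $U_1^0$ solves $2dy=\eta(0,y)$. Summing the moment bound over unit intervals gives $P(|y|>p)\le Ap^{-q}$. So $(1,0,\delta_0)$ is good for some finite $\delta_0>0$.

Let $\delta_i=2^{-i}\delta_0$ and $F_0=0$. Suppose that $(M^i,F_i,\delta_i)$ is good for all $i\le j$, and that $|F_{i+1}-F_i|\le C_1\delta_i$ for $i<j$. Then $|F_j-F_i|\le2C_1\delta_i$, and Lemma 2 together with (3) gives

$$\|U_r^{F_j}\|\le5C_1\delta_ir^2\qquad(r\ge M^i,\ i\le j).\tag{14}$$

If $i<j$ and $M^i\le r\le M^{i+1}$, then $\delta_i\le2\delta_j(M^j/r)^{1/2}$, because $M\ge4$. Thus (6) holds for the $j$th triple, and Lemma 3 produces the next one.

The forces $F_j$ converge, and we call their limit $F_c$. Since $|F_c-F_i|\le2C_1\delta_i$, (14) also holds at $F_c$ for every $i$. Therefore

$$\sigma(L)\le10C_1\delta_0L^{2-a},\qquad a=\log2/\log M.$$

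The lower bound was predicted in [3]. We prove it by the change-of-measure argument of [18]. Take any $y_0>2\sigma(L)$. Let $\mathcal A_F$ be the event that some $F$-stable configuration in $\Lambda_L$ vanishes on the boundary and takes values in $[-y_0,y_0]$. Then $P(\mathcal A_{F_c})\ge3/4$.

Put $p=6dy_0/L^2$. The event $\mathcal A_{F_c+p}$ implies $U_L^{F_c+p}(0)\le y_0$. By (3), its probability is at most $P(U_L^{F_c}(0)\le-2y_0)\le1/4$.

For these events, raising the force by $p$ is equivalent to adding the drift $p/\int\Gamma$ to $W_x$ on $[-y_0-1,y_0+1]$, for each $x\in\Lambda_L$. By the Cameron–Martin formula, the relative entropy of this change is at most $Ap^2L^d(y_0+1)$. By Pinsker's inequality it is at least $1/2$. Hence $y_0^2(y_0+1)\ge A^{-1}L^{4-d}$, which gives the lower bound. ∎

*The pinned and moving phases.—* It suffices to prove Theorem 2 at $x=0$. Put

$$L=L_c,\qquad s=\frac\epsilon{\kappa+5d},\qquad c_0=\frac1{C_0(\kappa+5d)}.$$

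The triple $(L,F_c,c_0\epsilon)$ is good. For this triple, Lemma 1 gives $P(E_k^\pm(s))\le m_k^{-q}$.

Call the level $k$ *bad* if $E_k^\pm(s;z,\lambda\pm s|x|^2)$ occurs for one of the two signs, for some $z\in Z$ with $|z|\le5\ell_{k+1}$, and for some $\lambda\in sL^2\mathbb Z$ with $|\lambda|\le17s\ell_{k+1}^2$. This has probability at most $Cm_k^{9(d+2)-q}$. Let $j$ be the least index such that no level $k\ge j$ is bad. Then

$$\langle\ell_j^2\rangle\le\ell_0^2+CL^2\sum_km_k^{18+9(d+2)-q}\le CL^2.\tag{15}$$

**The moving phase.** Let $F=F_c+\epsilon$. Put $v=sv_0/2$ and $t_0=32s\ell_j^2/v$, so that $\langle t_0\rangle\le CL^{d+2}$. Extend $h$ by zero to negative times, and suppose that $h(0,t_1)<vt_1/2$ for some $t_1\ge t_0$.

The function $h-vt+s|x|^2$ attains a minimum $-D$ on $\mathbb Z^d\times(-\infty,t_1]$, at a point $(x_*,t_*)$ with $t_*>0$. Here $D>vt_1/2\ge16s\ell_j^2$. Choose $k\ge j$ with

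$$16s\ell_k^2\le D+s|x_*|^2<16s\ell_{k+1}^2,$$

and choose $z\in Z$ within $L/2$ of $x_*$. On $z+\Lambda_{\ell_k}$ we have $|x|^2\ge|x_*|^2/2-4\ell_k^2$, and therefore

$$D+s|x|^2\ge4s\ell_k^2.\tag{16}$$

Round $vt_*-D\in[-D,D]$ down to $\lambda\in sL^2\mathbb Z$, and put $\psi=\lambda-s|x|^2$. The function $h-\psi$, centered at $(z,t_*)$, satisfies (b) and (c). It satisfies (a) at positive original times, because $F-2ds\ge F_c+\kappa s$. Nonpositive original times occur only if $t_*\le T_k$. In that case $vt_*\le s\ell_k^2$, so (16) gives $h-\psi\ge3s\ell_k^2$ at those times, and (a) requires nothing.

Thus the level $k$ is bad, a contradiction. Hence $h(0,t)\ge vt/2$ for all $t\ge t_0$, which proves (ii).

**The pinned phase.** Let $F=F_c-\epsilon$ and $F'=F_c-(\kappa+2d)s$. Put $V_N=V_{\Lambda_N}^{F'}$, and let $D$ be the maximum of $V_N-s|x|^2$, attained at $x_*$.

Suppose that $D\ge16s\ell_j^2$. Choose $k$ and $z$ as above, round $D$ up to $\lambda\in sL^2\mathbb Z$, and put $\psi=\lambda+s|x|^2$. In the medium $\eta^\psi$, the configuration $V_N-\psi\le0$ is $(F_c-\kappa s)$-free above $-\psi$. By (16), it realizes $E_k^+(s;z,\psi)$, again a contradiction. So $V_N\le16s\ell_j^2+s|x|^2$ for all $N$. The increasing limit $V$ is finite, nonnegative and $F'$-stable on $\mathbb Z^d$.

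Carry out this construction in the medium tilted by $\phi=s(1+|x|^2)$, and add $\phi$. We obtain a configuration $\hat V\ge\phi$ that is stable in the original medium at the force $F'-2ds>F$. By (15), $\langle\hat V(0)\rangle\le CsL^2$.

A solution of (1) starts strictly below $\hat V$ and grows at most linearly in $|x|$. If it ever reached $\hat V$, there would be a first contact at some site, with $\partial_th\ge0$. But at that contact,

$$\partial_th\le\Delta\hat V+F+\eta(x,\hat V)<0.$$

Hence $h<\hat V$ at all times, which proves (i). ∎

*Exponents and comparison.—* Suppose that $\sigma\sim L^\alpha$, that $L_c\sim\epsilon^{-\nu}$, and that the velocity behaves as $\epsilon^\theta$. Our definition of $L_c$ builds in the relation $\nu=1/(2-\alpha)$ of [2,3], and Theorem 2 shows that this static length bounds the dynamics on both sides of $F_c$. In every dimension we obtain

$$\alpha\le2-a,\qquad\nu\le1/a,\qquad\theta\le1+d\nu.$$

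The mean advance in the pinned phase diverges at most with exponent $\alpha\nu$. The onset time $t_0$ diverges at most with exponent $(d+2)\nu$. For Gaussian noise and $d<4$ we also have $\alpha\ge(4-d)/3$ and $\nu\ge3/(d+2)$.

The published numerical values for $d=1$, namely $\alpha\simeq1.25$, $\nu\simeq1.33$ and $\theta\simeq0.245$ [6], are consistent with these bounds. The value $\alpha=0.8$ used in [1] cannot be the exponent of the global width $\sigma$, since $\alpha\ge1$ in $d=1$.

The results have limits. Our $a$ is very small, and we neither compute the exponents nor prove that they exist. We do not show that $h/t$ converges or that the velocity vanishes at $F_c$. The substrate is a lattice. The noise must be stationary under all real shifts of the height, so obstacles at integer heights, as in the example of [9], are covered only after each column is given an independent uniform offset.

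In conclusion, for independent stationary columns of any intensity and in any dimension, the pinned and ballistic phases of (1) meet at a single force. This answers the question of [9] for this class of media. The pinning length, the onset time and the inverse velocity are all bounded by powers of the distance to the threshold, with no fitted parameter.
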